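\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\uu}{\mathsf u}
\newcommand{\pp}{\mathsf p}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}

\title{\textbf{On the topology and the spectrum of complete bounded minimal submanifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Calabi--Yau existence theory from minimal surfaces to minimal submanifolds of any dimension $m\ge2$ and any topology. Let $n\ge 3m-1$. We prove that every open $m$-manifold admits a complete minimal embedding into the unit ball of $\R^n$, and a complete proper one into every convex domain. Moreover, every compact minimal $m$-submanifold of $\R^n$ with boundary is a uniform limit of complete ones, with the same topology and almost the same conformal structure. The main tool is a boundary deformation, modelled on a minimal submanifold that joins a half-space to a cone over a flat torus, which replaces the Weierstrass representation. As a consequence, S.T. Yau's question on the discreteness of the spectrum has both answers on every open manifold. We also construct a complete bounded minimal disk in $\R^3$ which is not a covering and whose spectrum is a half-line, answering a question of Bessa, Jorge and Mari.
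\end{abstract}

\section{Introduction}

In 1965, E. Calabi \cite{Ca} conjectured that a complete minimal hypersurface of Euclidean space cannot be bounded. After L. Jorge and F. Xavier \cite{JX} had found a complete non-flat minimal surface in a slab, N. Nadirashvili \cite{Na} disproved the conjecture by immersing a complete minimal disk into a ball of $\R^3$. S.T. Yau \cite{Yau} then asked for a description of such objects. In particular, he asked whether they can be embedded and whether their spectrum is discrete.

For surfaces, these questions led to a very flexible existence theory:
\begin{itemize}
\item[$(i)$] F. Mart\'in and S. Morales \cite{MM} constructed complete proper minimal disks in every convex domain of $\R^3$, and L. Ferrer, Mart\'in and W. Meeks \cite{FMM} replaced the disk by any open orientable surface;
\item[$(ii)$] Mart\'in and Nadirashvili \cite{MN} obtained complete minimal disks spanning Jordan curves of Hausdorff dimension one;
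\item[$(iii)$] developing the Riemann--Hilbert method of \cite{AF}, A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F.J. L\'opez \cite[Theorem 1.1]{ADFL} proved that every conformal minimal immersion of a compact bordered Riemann surface into $\R^n$, $n\ge3$, is a uniform limit of continuous maps that are complete conformal minimal immersions in the interior. For $n\ge5$ they obtained embeddings, both here and in $(i)$.
\end{itemize}
All these results rest on the Weierstrass representation, and much less has been published in dimension $m\ge3$:
\begin{itemize}
\item[$(iv)$] besides products of surfaces, there are complete proper complex submanifolds of the ball, see \cite{Gl, AGL, DD}. Their dimension $m$ is even and, being Stein, they have the homotopy type of a complex of dimension at most $m/2$;
\item[$(v)$] S. Aryan and A. McWeeney \cite{AM} recently glued catenoids to produce complete, embedded, non-proper minimal hypersurfaces. These are unbounded and have infinitely many ends.
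\end{itemize}

The purpose of this paper is to prove the counterparts of $(i)$, $(ii)$ and $(iii)$ in every dimension. An \emph{open manifold} is a connected, non-compact smooth manifold without boundary.

\begin{theorem}\label{t:top}
Let $m\ge2$ and $n\ge3m-1$. Every open $m$-manifold $M$ admits a complete minimal embedding into the unit ball $\B^n\subset\R^n$. More precisely, for every non-empty convex open set $D\subset\R^n$ there is a complete minimal embedding $\varphi\colon M\to D$ which is proper in $D$.
\end{theorem}

\begin{remark}
The manifold need not be orientable or of finite topology, and its smooth structure is prescribed. For instance, $\R^3$ and the Whitehead manifold are complete minimal submanifolds of $\B^8$, and every exotic $\R^4$ is one of $\B^{11}$. For $m=2$, the condition on $n$ is the condition $n\ge5$ of $(iii)$.
\end{remark}

\begin{remark}
Some restriction on $n$ is needed for embeddings, by T. Colding and W. Minicozzi \cite{CM}. We do not claim that $3m-1$ is optimal, and our method does not reach hypersurfaces.
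\end{remark}

The second result says that completeness can be achieved by an arbitrarily small uniform perturbation. We write $g_\varphi$ for the metric induced by $\varphi$.

\begin{theorem}\label{t:unif}
Let $m\ge2$ and $n\ge3m-1$. Let $\varphi_0\colon K\to\R^n$ be a minimal immersion of a compact $m$-manifold with boundary, and let $\eps>0$. Then there is a topological embedding $\varphi\colon K\to\R^n$ such that
\begin{itemize}
\item[$(a)$] $|\varphi-\varphi_0|<\eps$ on $K$, and $\varphi$ is a complete minimal embedding on $\inte K$;
\item[$(b)$] $f g_{\varphi_0}\le g_\varphi\le(1+\eps)fg_{\varphi_0}$ on $\inte K$, for some positive function $f$;
\item[$(c)$] the limit set $\varphi(\partial K)$ has Hausdorff dimension $m-1$.
\end{itemize}
\end{theorem}

We now turn to the spectrum. G.P. Bessa, Jorge and J.F. Montenegro \cite{BJMo} showed that it is discrete for complete minimal submanifolds that are proper in a ball. Bessa, Jorge and L. Mari \cite{BJM, BJM2} replaced properness by a smallness condition on the limit set. They observed that infinite coverings of bounded minimal surfaces have essential spectrum, and asked \cite[Open problem (3)]{BJM} for a complete bounded minimal surface in $\R^3$ with essential spectrum which does not factor through a covering.

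By Theorem \ref{t:top} and \cite{BJMo}, every open manifold is a complete bounded minimal submanifold with discrete spectrum. On the other hand, the spectrum of a minimal $m$-submanifold of $\B^n$ always lies in $[\lambda_1(\B^m),+\infty)$, where $\lambda_1(\B^m)$ is the first Dirichlet eigenvalue of the flat unit ball (compare \cite{CLY}). This opposite extreme also occurs on every open manifold.

\begin{theorem}\label{t:spec}
\begin{itemize}
\item[$(a)$] If $m\ge2$ and $n\ge3m-1$, every open $m$-manifold admits a complete injective minimal immersion into $\B^n$ such that
\begin{equation}\label{e:spec}
\sigma(-\Delta)=\sigma_\ess(-\Delta)=[\lambda_1(\B^m),+\infty).
\end{equation}
\item[$(b)$] There is a complete minimal immersion of the open disk into $\B^3$ which satisfies \eqref{e:spec} with $m=2$ and does not factor through any non-trivial covering.
\end{itemize}
\end{theorem}

Theorem \ref{t:top} is a case of an approximation theorem of Runge type, Theorem \ref{t:main}, which we state and prove in Section \ref{s:main} together with Theorem \ref{t:unif}. Section \ref{s:spec} contains the proof of Theorem \ref{t:spec} and some open problems.

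\section{Setting, notation and preliminaries}

Throughout, $m\ge2$ and $d=m-1$. The letter $K$ denotes a compact smooth $m$-manifold, each component of which has non-empty boundary. A minimal immersion of $K$ is understood to extend minimally a little beyond $\partial K$. Unless otherwise stated, approximation on a compact set is meant in the $C^\infty$ topology. We write $\dist_\varphi$ for the distance of $g_\varphi$. The conformal distortion between two scalar products is
$$
\dd(g_1,g_2)=\log\frac{\max_{w\neq0}g_1(w,w)/g_2(w,w)}{\min_{w\neq0}g_1(w,w)/g_2(w,w)}.
$$
It is symmetric, satisfies the triangle inequality, and is unchanged if either argument is rescaled.

Let $H(\varphi)=\Delta_{g_\varphi}\varphi$ be the mean curvature vector of an immersion $\varphi$. In coordinates it is a smooth function of $(D\varphi,D^2\varphi)$, homogeneous of degree $-1$. Let $\Pi_\varphi$ be the projection onto the normal bundle. For a normal field $v$ we set
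$$
\HH_\varphi(v)=\Pi_\varphi H(\varphi+v),\qquad J_\varphi=D\HH_\varphi(0).
$$
As long as the tangent planes of $\varphi+v$ are close to those of $\varphi$, the equation $\HH_\varphi(v)=0$ means that $\varphi+v$ is minimal. The principal part of $J_\varphi$ is the Laplacian. If $\varphi$ is minimal, with second fundamental form $A$, then $J_\varphi v=\Delta^\perp v+\sum\langle v,A_{ij}\rangle A_{ij}$ is the Jacobi operator. We fix $k=m+2$, so that the Sobolev space $H^k$ is an algebra contained in $C^2$.

An immersion is \emph{self-transverse} if $0$ is a regular value of $(p,q)\mapsto\varphi(p)-\varphi(q)$ off the diagonal. For $n>2m$ this means that it is injective. The next lemma collects three consequences of unique continuation. The duality argument goes back to Lax and Malgrange \cite{Mal}.

\begin{lemma}\label{l:soft}
\begin{itemize}
\item[$(i)$] For every smooth immersion $\varphi\colon K\to\R^n$, the operator $J_\varphi\colon H^{k+2}\to H^k$ has a bounded right inverse.
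\item[$(ii)$] Every minimal immersion of $K$ can be approximated by self-transverse ones.
\item[$(iii)$] Let $K$ be a domain in an open manifold $M$, and let $Z$ be a compact subset of a two-sided embedded hypersurface of $M$. Let $\varphi$ be an immersion of a neighbourhood of $K\cup Z$ which is minimal near $K$. Then $\varphi$ can be approximated, smoothly on $K$ and uniformly on $Z$, by minimal immersions of neighbourhoods of $K\cup Z$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Extend $\varphi$ smoothly to a manifold $K^+$ obtained by adding a collar. The Dirichlet problem for $J_\varphi$ on $K^+$ is solvable when the datum is orthogonal to a finite-dimensional space of solutions of the adjoint equation. By Aronszajn's unique continuation theorem \cite{Ar}, which applies to systems whose principal part is the Laplacian, these solutions are determined by their restrictions to $K^+\setminus K$. Hence any $f\in H^k(K)$ has an extension orthogonal to them. Thus $J_\varphi$ is a surjection between Hilbert spaces.

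$(ii)$ We claim that Jacobi fields take arbitrary normal values at two distinct interior points $p,q$. Suppose that the functional $v\mapsto\langle v(p),a\rangle+\langle v(q),b\rangle$, with $a,b$ normal, vanishes on $\ker J_\varphi$. By $(i)$ there is a distribution $\phi$ on $K^+$, supported in $K$, with $J_\varphi^*\phi=a\delta_p+b\delta_q$. By unique continuation $\phi$ is supported in $\{p,q\}$. If $\phi\neq0$, then $J_\varphi^*\phi$ has order at least two. Hence $a=b=0$, which proves the claim.

Apply the claim on a domain slightly larger than $K$. The pairs $p\ne q$ in $K$ with $\varphi(p)=\varphi(q)$ form a compact set. So, by $(i)$ and the implicit function theorem, there is a finite-dimensional family $\varphi_a$ of minimal immersions, with $\varphi_0=\varphi$, such that $(p,q,a)\mapsto\varphi_a(p)-\varphi_a(q)$ is a submersion near all these pairs. Sard's theorem concludes the proof.

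$(iii)$ The hypersurface is non-characteristic. Hence the equation $\HH_\varphi(v)=0$ with zero Cauchy data determines the Taylor series of $v$ along it, and this series vanishes near $K$. By Borel's lemma it is realized near $Z$ by a field $v$ supported away from $K$. Replacing $\varphi$ by $\varphi+v$, we may assume that $H(\varphi)$ vanishes to infinite order on $K\cup Z$.

Fix a small compact neighbourhood of $K\cup Z$. Let $\chi_\delta$ equal $1$ near $K\cup Z$, have support in its $\delta$-neighbourhood, and satisfy $|D^j\chi_\delta|\le C_j\delta^{-j}$. Then $\chi_\delta H(\varphi)\to0$ smoothly as $\delta\to0$. By $(i)$ and the implicit function theorem, the equation $\HH_\varphi(v_\delta)=(1-\chi_\delta)H(\varphi)$ has solutions $v_\delta\to0$ on the fixed neighbourhood. The immersions $\varphi+v_\delta$ are minimal near $K\cup Z$, and elliptic estimates give smooth convergence in the interior.
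\end{proof}

\section{The main theorem and its proof}\label{s:main}

\begin{theorem}\label{t:main}
Let $M$ be an open $m$-manifold, $m\ge2$, and let $D\subset\R^n$ be a convex open set, $n\ge3m-1$. Let $K\subset M$ be a compact smooth domain, possibly disconnected, such that no component of $M\setminus K$ is relatively compact. Then every minimal immersion $\varphi_0\colon K\to D$ can be approximated on $K$ by complete minimal embeddings $M\to D$ that are proper in $D$.
\end{theorem}

Theorem \ref{t:top} follows by taking for $\varphi_0$ a small flat ball.

The scheme of the proof is Nadirashvili's \cite{Na}. If the boundary moves by $\delta$ orthogonally to the position vector, the intrinsic radius grows by about $\delta$ and the extrinsic radius only by about $\delta^2$. The difficulty is that $\delta$ must not depend on the curvature created by the previous steps. For surfaces, the Riemann--Hilbert method \cite{AF, ADFL} achieves this by attaching, approximately, a disk to each boundary point. We attach instead a cone over a flat $d$-torus. To do so we add $d$ normal waves of a large frequency $\lambda$, in the manner of Nash's twists \cite{Nash}, which decay exponentially towards the interior.

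The resulting immersion is minimal up to a relative error of about $\lambda^{-1}$, and its length scale $\ell$ grows by a factor $\lambda$ along the cones. We correct it in weighted spaces, as is usual in gluing constructions, but we impose no boundary condition. A correction of size $\lambda^{-1}\ell^\gamma$ remains small compared with $\ell$ provided that $\gamma<2$. The key estimate, Lemma \ref{l:pos}, shows that the Jacobi operator is coercive at all the frequencies that could produce a faster growth.

\subsection*{The model}

Let $h$ be a positive symmetric $d\times d$ matrix with $\det h=1$. For $(y,\sigma)\in\R^d\times\R$ consider
\begin{equation}\label{e:F}
F_h(y,\sigma)=\big(h^{1/2}y,\ x(\sigma),\ \rho_1(\sigma)e^{iy_1},\dots,\rho_d(\sigma)e^{iy_d}\big)\in\R^d\times\R\times\C^d\subset\R^n.
\end{equation}
These maps are equivariant under a group of screw motions; see \cite{LL} for other minimal submanifolds swept out by such motions. Set
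$$
S=h+\diag(\rho_j^2),\qquad \ell=(\det S)^{1/(2d)}\ge1,
$$
and let $S^{jl}$ be the entries of $S^{-1}$. We impose
\begin{equation}\label{e:ode}
x'=\ell^{1-d},\qquad(\ell^{d-1}\rho_j')'=\ell^{d+1}S^{jj}\rho_j,\qquad(\rho,\rho')\to0\ \text{ as }\sigma\to-\infty.
\end{equation}
Multiplying the second equation by $2\ell^{d-1}\rho_j'$, summing over $j$ and integrating, we obtain $\ell^{2d-2}|\rho'|^2=\ell^{2d}-1$, that is, $x'^2+|\rho'|^2=\ell^2$. The induced metric is therefore $\ell^2d\sigma^2+S$, with Laplacian
$$
\ell^{-d-1}\partial_\sigma(\ell^{d-1}\partial_\sigma)+\sum S^{jl}\partial_j\partial_l.
$$
By \eqref{e:ode} all the components of $F_h$ are harmonic, so $F_h$ is a minimal immersion. We shall use the bounded variables
$$
z=1/\ell,\qquad \uu=\rho/\ell,\qquad \pp=\rho'/\ell.
$$

\begin{lemma}\label{l:model}
There are $\eps_0,\delta_0>0$ and solutions of \eqref{e:ode} on $\R$, depending smoothly on $h$ for $\dd(h,I)\le\eps_0$, with the following properties. For $h=I$ all the $\rho_j$ coincide, and
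\begin{itemize}
\item[$(i)$] $\rho$ and $x-\sigma$ are $O(e^{\sigma/2})$ as $\sigma\to-\infty$;
\item[$(ii)$] $(z,\uu_j,\pp_j)=(0,1,d^{-1/2})+O(e^{-\delta_0\sigma})$ and $e^{-\sigma/\sqrt d}\ell=\ell_\infty(h)+O(e^{-\delta_0\sigma})$ as $\sigma\to+\infty$, where $\ell_\infty$ is smooth and positive;
\item[$(iii)$] $(z,\uu,\pp)$ differs from its value for $h=I$ by $O(\dd(h,I))$, uniformly in $\sigma$.
\end{itemize}
The bounds in $(i)$ and $(ii)$ also hold for all derivatives in $(\sigma,h)$.
\end{lemma}

\begin{proof}
For $h=I$, let all the $\rho_j$ equal a positive solution $r$ of
$$
r'=d^{-1/2}\big(\ell^2-\ell^{2-2d}\big)^{1/2},\qquad\ell^2=1+r^2.
$$
It is defined on $\R$ and increases from $0$ to $+\infty$, and differentiation gives \eqref{e:ode}.

For general $h$, the linearization of the system at $\rho=\rho'=0$ is $\rho_j''=h^{jj}\rho_j$. This equilibrium is hyperbolic, with exponents close to $\pm1$ if $h$ is close to $I$. Choose a point of its local unstable manifold which depends smoothly on $h$ and, for $h=I$, lies on the above orbit. The solutions through these points satisfy $(i)$, after normalizing the additive constant in $x$.

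Near $+\infty$ put $\hat S=z^2h+\diag(\uu_j^2)$ and $\mu=\ell'/\ell=\frac1d\sum\hat S^{jj}\uu_j\pp_j$. The system becomes
$$
z'=-\mu z,\qquad\uu_j'=\pp_j-\mu\uu_j,\qquad\pp_j'=\hat S^{jj}\uu_j-d\,\mu\,\pp_j
$$
on the invariant manifold $\{\det\hat S=1,\ |\pp|^2+z^{2d}=1\}$. For every $h$, the point $z=0$, $\uu_j=1$, $\pp_j=d^{-1/2}$ is an equilibrium, and the orbit for $h=I$ converges to it. Tangent vectors at this point satisfy $\sum\dot\uu_j=\sum\dot\pp_j=0$, so that $\dot\mu=0$. The linearization is
$$
\dot z'=-\dot z/\sqrt d,\qquad\dot\uu'=\dot\pp-\dot\uu/\sqrt d,\qquad\dot\pp'=-\dot\uu-\sqrt d\,\dot\pp,
$$
whose eigenvalues have negative real part. Hence, for $h$ near $I$, our orbits converge to the equilibrium exponentially, together with their derivatives in $h$. Integrating $\mu=\ell'/\ell$ completes the proof of $(ii)$. Finally, $(iii)$ holds because $\partial_h(z,\uu,\pp)$ is bounded on $\R$.
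\end{proof}

For $h=I$ we have $S=\ell^2I$. Thus $(iii)$ gives a constant $C_1=C_1(m)$ such that
\begin{equation}\label{e:metric}
\ell^2d\sigma^2+S\ge d\sigma^2+h,\qquad\dd\big(\ell^2d\sigma^2+S,\ d\sigma^2+h\big)\le C_1\dd(h,I).
\end{equation}

Let $b_j,b_j^*$ be the real basis of the $j$-th factor of $\C^d$, and let $E_j$ generate its rotations: $E_jb_j=b_j^*$ and $E_jb_j^*=-b_j$. Trivialize the normal bundle of $F_h$ by an orthonormal frame which is parallel along $y=0$ and invariant under the screw motions. Then $\nabla^\perp_j=\partial_j+\Omega_j$, where $\Omega_jv=(E_jv)^\perp$. After a Fourier transform in $y$, the operator $\ell^2J_{F_h}$ becomes
\begin{equation}\label{e:four}
v\longmapsto\ell^{1-d}(\ell^{d-1}v')'-\LL_\xi(\sigma)v,\qquad\xi\in\R^d,
\end{equation}
where $\LL_\xi$ is the Hermitian matrix defined by
$$
\langle\LL_\xi v,v\rangle=\sum_{j,l}\hat S^{jl}\big\langle(i\xi_j+\Omega_j)v,(i\xi_l+\Omega_l)v\big\rangle-\ell^2|\langle A,v\rangle|^2.
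$$
The normal space, $\Omega_j$ and $\ell A$ are smooth functions of $(h,z,\uu,\pp)$. Therefore the coefficients of \eqref{e:four} converge exponentially as $\sigma\to\pm\infty$. In the limit $\sigma\to+\infty$ we have $\hat S=I$ and the vectors $b_j^*$ are tangent, so $\Omega_j=0$. Hence
\begin{equation}\label{e:upper}
\LL_\xi(+\infty)\le|\xi|^2.
\end{equation}

\begin{lemma}\label{l:pos}
If $\eps_0=\eps_0(m)$ is small enough, there are $c_0>0$ and $\zeta_0\in(0,2+2/d)$ such that $\LL_\xi(\sigma)\ge c_0|\xi|^2$ for all $\sigma$, whenever $|\xi|^2\ge\zeta_0$ and $\dd(h,I)\le\eps_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:model}$(iii)$ and uniform continuity, it suffices to treat $h=I$ and $\zeta:=|\xi|^2\ge2+2/d$. We write $\uu,\pp$ for the common values of the $\uu_j,\pp_j$, and set $a=z^2$, $\eta=\pp^2$. Then $\uu^2=1-a$ and $\eta=(1-a^d)/d$, so
\begin{equation}\label{e:eta}
\uu^2z^{2d}\le\eta\le\min\{1-a,\,1/d\}.
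\end{equation}
Let $e_1,\dots,e_d,e_0$ be the standard basis of $\R^d\times\R$, and let $b=d^{-1/2}\sum b_j$. At $y=0$, an orthonormal tangent frame consists of the vectors $ze_j+\uu b_j^*$ and $z^de_0+\sqrt d\,\pp\,b$, the last of which gets the index $0$. Put
$$
\nu_j=-\uu e_j+zb_j^*,\qquad\nu_0=-\sqrt d\,\pp\,e_0+z^db.
$$
A complexified normal vector has the form $v=\sum_{j\ge1}\alpha_j\nu_j+\alpha_0\nu_0+v'+v''$, where $v'$ is a combination of the $b_j$ orthogonal to $b$, and $v''$ is orthogonal to $\R^d\times\R\times\C^d$. With $\alpha=(\alpha_1,\dots,\alpha_d)$ and $q_j=\langle v,b_j\rangle$, we have
$$
|v|^2=|\alpha|^2+|q|^2+d\,\eta|\alpha_0|^2+|v''|^2,\qquad\Omega_jv=z(q_j\nu_j-\alpha_jb_j^\perp),\qquad|b_j^\perp|^2=1-\eta.
$$
Consequently
$$
\sum_j|(i\xi_j+\Omega_j)v|^2\ge\zeta|v|^2+a|q|^2+a(1-\eta)|\alpha|^2-4\sqrt{a\zeta}\,|\alpha||q|.
$$
The non-zero components of the second fundamental form are
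$$
\ell A_{jj}=-\uu\,b_j^\perp,\qquad\ell A_{0j}=\pp z\,\nu_j,\qquad\ell A_{00}=\sqrt d\,\uu z^d\nu_0,
$$
so that $\ell^2|\langle A,v\rangle|^2=\uu^2|q|^2+2a\eta|\alpha|^2+d\,\uu^2z^{2d}|\alpha_0|^2$. Using \eqref{e:eta}, we get
\begin{align*}
\langle\LL_\xi v,v\rangle\ge{}&(\zeta+a-3a\eta)|\alpha|^2+(\zeta+2a-1)|q|^2-4\sqrt{a\zeta}\,|\alpha||q|\\
&+(\zeta-1)\big(d\,\eta|\alpha_0|^2+|v''|^2\big).
\end{align*}
The quadratic form in $(|\alpha|,|q|)$ has positive diagonal entries and determinant
$$
\mathcal D(\zeta)=\zeta^2-(1+a)\zeta+2a^2-a-3a\eta(\zeta+2a-1).
$$
Since $a\eta\le1/4$, the function $\mathcal D$ is increasing for $\zeta\ge2$. Moreover $\zeta\ge2+2\eta$ and $1-a^2\ge\eta(1+a)$. Hence
\begin{align*}
\mathcal D(\zeta)\ge\mathcal D(2+2\eta)&=2-3a+2a^2-5a\eta+6\eta(1-a^2)+(4-6a)\eta^2\\
&\ge2-3a+2a^2-5a\eta+10\eta^2\ \ge\ 2-3a+\tfrac{11}8a^2\ \ge\ \tfrac38.
\end{align*}
This proves the estimate for $\zeta$ in any bounded range. For large $\zeta$ it is clear, because $\Omega_j$ and $\ell A$ are bounded.
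\end{proof}

Since $d\,\zeta_0<2(d+1)$, we can fix $\gamma$, and then $\kappa$ and $\beta$, such that
\begin{equation}\label{e:gamma}
1<\gamma<2,\quad\gamma(\gamma+d-1)>d\,\zeta_0,\qquad\kappa=\frac\gamma{\sqrt d},\qquad0<\beta\le\min\Big\{\frac12,\kappa,\sqrt{\frac{c_0\zeta_0}2}\Big\}.
\end{equation}
Our weight is $\omega(\sigma)=e^{\beta\sigma}+e^{\kappa\sigma}$. In the next lemma, norms refer to the flat metric in the variables $(y,\sigma)$.

\begin{lemma}\label{l:lin}
There is a constant $C$ with the following property. Let $T\ge2$ and $\dd(h,I)\le\eps_0$, and let $\mathcal I\subset[-T,T]$ be an interval of length at least one. Then $\ell^2J_{F_h}$ has a linear right inverse $G$ on $\R^d\times\mathcal I$ with
$$
\|Gf/\omega\|_{H^{k+2}}\le T^C\|f/\omega\|_{H^k}.
$$
\end{lemma}

\begin{proof}
We may extend $f$ to a larger slab and use interior elliptic estimates. So it suffices to obtain the bound $\|v/\omega\|_{L^2}\le T^C\|f/\omega\|_{L^2}$ on $\R^d\times[-T,T]$, with $T$ large. By Plancherel's theorem, it is enough to solve the ordinary differential equation given by \eqref{e:four} with this bound, uniformly in $\xi$. Indeed, the solution of least norm is linear in $f$ and continuous in $\xi$. We normalize $\|f/\omega\|_{L^2}=1$.

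If $|\xi|^2\ge\zeta_0$, the Dirichlet problem on $[-T,T]$ is solvable by Lemma \ref{l:pos}. Let $\phi>0$, multiply the equation by $\ell^{d-1}\phi^{-2}\bar v$, and use the identity $\operatorname{Re}\langle v',(\phi^{-2}v)'\rangle=|(v/\phi)'|^2-(\phi'/\phi)^2|v/\phi|^2$. This gives
\begin{equation}\label{e:energy}
\|\ell^{(d-1)/2}v/\phi\|_{L^2}\le C\|\ell^{(d-1)/2}f/\phi\|_{L^2}\qquad\text{whenever }(\phi'/\phi)^2\le c_0|\xi|^2/2.
\end{equation}
For large $|\xi|$ we can take $\phi=\ell^{(d-1)/2}\omega$, and we are done. From now on $\xi$ lies in a bounded set.

We first solve the equation near the two ends. The limit operators at $\pm\infty$ have constant coefficients. After diagonalizing $\LL_\xi(\pm\infty)$, each component is a product $(\partial_\sigma-r_1)(\partial_\sigma-r_2)$ with $r_1,r_2\in\C$ bounded. On an interval of length at most $T$, and in $L^2$ with any exponential weight, $\partial_\sigma-r$ has a right inverse of norm at most $T$: one integrates from the endpoint for which the weighted kernel is bounded by one. So the limit operators have right inverses from weighted $L^2$ to weighted $H^2$ of norm at most $CT^2$. If $T_0$ is a large multiple of $\log T$, the coefficients of \eqref{e:four} are within $T^{-3}$ of their limits for $|\sigma|\ge T_0$. A Neumann series then solves the equation on $[-T,-T_0]$ and on $[T_0,T]$.

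Cut off these two solutions and subtract them. We are left with a datum supported in $|\sigma|\le T_0+1$, of norm at most $T^C$. On this interval all our weights lie between $T^{-C}$ and $T^C$. If $|\xi|^2\ge\zeta_0$, we conclude by \eqref{e:energy} with $\phi=e^{\beta\sigma}$, because $\ell\ge1$ and $e^{\beta\sigma}\le\omega$.

If $|\xi|^2\le\zeta_0$, we take the solution that vanishes for $\sigma\le-T_0-1$. By Gronwall's inequality, $|v|+|v'|\le T^C$ up to $\sigma=T_0+1$. Beyond that point $v$ solves the homogeneous equation. By \eqref{e:upper} and \eqref{e:gamma}, the characteristic roots $r$ of the limit system satisfy
$$
r^2+\frac{d-1}{\sqrt d}\,r\ \le\ \zeta_0\ <\ \kappa^2+\frac{d-1}{\sqrt d}\,\kappa,
$$
where the left-hand side is real. Their real parts are therefore uniformly smaller than $\kappa$. Since the coefficients converge exponentially, $|v|\le T^Ce^{\kappa\sigma}$ for $\sigma\ge0$, which gives the required bound.
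\end{proof}

\subsection*{The fundamental lemma}

From now on $n\ge3m-1$. The next lemma moves a piece of the boundary by a prescribed amount $L$, almost orthogonally to a prescribed field $V$. No smallness of $L$ is required.

\begin{lemma}\label{l:fund}
Let $\varphi\colon K\to\R^n$ be a minimal immersion and $g=g_\varphi$. Let $U\subset\partial K$ be a closed ball with coordinates $t=(t_1,\dots,t_d)$ such that
$$
\vartheta:=\max_U\dd\big(g|_{\partial K},|dt|^2\big)\le\eps_0.
$$
Let $L\colon K\to[0,+\infty)$ and $V\colon K\to\R^n$ be continuous, with $L|_{\partial K}$ supported in the interior of $U$. Let $Q\subset\inte K$ be compact, let $\mathcal U$ be an open neighbourhood of $U$ in $K$, and let $\eps>0$. Then there is a minimal immersion $\tilde\varphi\colon K\to\R^n$ such that
\begin{itemize}
\item[$(i)$] $\tilde\varphi$ is as close as desired to $\varphi$, smoothly on $Q$ and in $C^1$ on $K\setminus\mathcal U$;
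\item[$(ii)$] $|\tilde\varphi-\varphi|<L+\eps$ and $|\langle\tilde\varphi-\varphi,V\rangle|<\eps$ on $K$, and $|\tilde\varphi-\varphi|>L-\eps$ on $\partial K$;
\item[$(iii)$] $g_{\tilde\varphi}>(1-\eps)g$ and $\dd(g_{\tilde\varphi},g)<C_1\vartheta+\eps$ on $K$;
\item[$(iv)$] $\dist_{\tilde\varphi}(Q,p)>L(p)-\eps$ for every $p\in\partial K$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the approximate solution.} Write $g|_U=c(t)^2h(t)$ with $\det h=1$. Choose collar coordinates $(t,s)\in U\times(-s_0,0]$ such that $g=c^2(h+ds^2)$ at $s=0$. Fix a number $\eps'>0$, much smaller than $\eps/(1+\max L)$.

The normal bundle has rank $n-m\ge2d+1$, which exceeds $\dim U$. So the normal part of $V|_U$ is $\eps'$-close to a smooth normal field without zeros. The orthogonal complement of this field in the normal bundle has rank at least $2d$, and is trivial over $U$. We therefore find orthogonal maps $O(t)$ of $\R^n$, smooth in $t$, such that
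\begin{equation}\label{e:O}
c\,O(t)(h^{1/2}y,\varsigma,0)=d\varphi_{(t,0)}(y,\varsigma),\qquad|\langle O(t)w,V(t,0)\rangle|\le\eps'|w|\quad\text{for }w\in\C^d.
\end{equation}

Let $\lambda$ be a large parameter, and set
$$
\Lambda=\lambda^{C_0+1},\qquad T=\beta^{-1}\log\Lambda,\qquad R=T^{C_2}.
$$
The exponents $C_0,C_2\ge2$ will be fixed in Step 2. All constants below may depend on the data of the lemma, but not on $\lambda$. Note that every power of $T$ or $R$ is $\lambda^{o(1)}$.

Take a smooth function $L_1>0$ on $U$ with $|L_1-L|<\eps'$. Take also a smooth function $\theta\colon U\to[0,1]$, supported in the interior of $U$, which equals $1$ on the support of $L|_{\partial K}$. Define
$$
\tau_1=\sqrt d\,\log\frac{\lambda L_1}{\sqrt d\,c\,\ell_\infty(h)},\qquad\tau=\theta\tau_1-6T(1-\theta),\qquad\sigma=\lambda s+\tau(t).
$$
The function $\tau$ and its derivatives are $O(T)$, and $\sigma\le\tau_1\le\sqrt d\log\lambda+C$.

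Fix a smooth function $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,+\infty)$. For $2\le j\le5$ put $\chi_j=\chi(\sigma+jT)$, extended by zero to $K$. We call $\{\sigma\ge-5T\}$ the \emph{layer}. It lies over the support of $\theta$, and $|s|\le CT/\lambda$ on it. With $P_h(y,\sigma)=F_h(y,\sigma)-(h^{1/2}y,\sigma,0)$, set
$$
X=\lambda\varphi+\chi_5\,c(t)\,O(t)\,P_{h(t)}(\lambda t,\sigma).
$$

In Steps 1--3, derivatives and balls refer to the metric $\lambda^2g$. On the collar we use the coordinates $(y,\varsigma)=(\lambda t,\lambda s)$. We introduce on $K$ the weights
$$
\ell_*=1+\chi_5e^{\sigma/\sqrt d},\qquad\omega_j=\chi_5\,\omega(\sigma)+\Lambda^{-j}\quad(j=2,3).
$$
Their logarithms have bounded derivatives, and on the layer $\ell_*$ is comparable to the function $\ell$ of the model. Moreover,
\begin{equation}\label{e:weights}
\ell_*\le C\lambda,\qquad\frac{\omega_2}{\ell_*}\le C\lambda^{\gamma-1},\qquad\frac{\omega_2^2}{\ell_*\omega_3}\le C\lambda^{\gamma-1}.
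\end{equation}

Freezing the slow variable at $t_0$ gives the exactly minimal immersion
$$
X_{t_0}(y,\varsigma)=c(t_0)O(t_0)F_{h(t_0)}\big(y,\varsigma+\tau(t_0)\big).
$$
By Lemma \ref{l:model}, $P_h$ and its derivatives in $(y,\sigma,h)$ are $O(e^{\sigma/2})$ for $\sigma\le0$ and $O(\ell)$ for $\sigma\ge0$. Also, $e^{-5T/2}\le\Lambda^{-5}$. Let $1\le r\le CR$. On the part of the layer where $|y-\lambda t_0|\le r$, the functions $c,O,h,\tau$ and $d\varphi$ vary by $O(rT/\lambda)$. Hence \eqref{e:O} gives, on this set,
\begin{equation}\label{e:freeze}
|D^j(X-X_{t_0})|\le C_j\,rT\lambda^{-1}\ell_*\qquad(j\ge1).
\end{equation}
In particular $X$ is an immersion, $g_X$ is comparable to $\ell_*^2\lambda^2g$, and the coefficients of $\ell_*^2J_X$ are bounded together with their derivatives.

We claim that
\begin{equation}\label{e:error}
\ell_*^2\,|D^jH(X)|\le C_j\,T\lambda^{-1}\omega_3\qquad(j\ge0).
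\end{equation}
Off the layer $H(X)=0$. Where $-5T\le\sigma\le-5T+1$, the left-hand side is $O(\Lambda^{-5})$, which is enough. Fix a large constant $\sigma_0$. Where $\sigma\ge-\sigma_0$, the claim follows from \eqref{e:freeze} with $r=1$, the homogeneity of $H$, and the inequality $\ell_*\le C\omega$.

In the remaining region write $X=Y+P$ and $X_{t_0}=Y_0+P_0$, where $Y=\lambda\varphi$, $Y_0$ is affine, and $P_0$ is $P$ frozen at $t_0$. Since $Y$, $Y_0$ and $Y_0+P_0$ are minimal,
$$
H(X)=\big[H(Y+P)-H(Y+P_0)\big]+\big[H(Y+P_0)-H(Y)-H(Y_0+P_0)+H(Y_0)\big].
$$
The first bracket is controlled by the derivatives of $P-P_0$. The second is a mixed second difference, controlled by products of derivatives of $Y-Y_0$ and of $P_0$. For $|y-\lambda t_0|\le1$, both brackets and their derivatives are $O(T\lambda^{-1}e^{\sigma/2})$. Since $\beta\le1/2$, this proves \eqref{e:error}.

\medskip\noindent\emph{Step 2: the linearized equation.} For normal fields along $X$ set
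$$
\|v\|_*=\sup_{p\in K}\|v/\omega_2\|_{H^{k+2}(B_R(p))},\qquad\|f\|_{**}=\sup_{p\in K}\|\ell_*^2f/\omega_3\|_{H^k(B_R(p))}.
$$
We show that $J_X$ has a right inverse $\mathcal G$ with
\begin{equation}\label{e:G}
\|\mathcal Gf\|_*\le T^C\|f\|_{**}.
\end{equation}
Let $\|f\|_{**}=1$. By a Neumann series, it suffices to find $v$, linear in $f$, with $\|v\|_*\le T^C$ and $\|J_Xv-f\|_{**}\le1/2$. To compare operators on different normal bundles, we let them act on $\R^n$-valued maps by first applying the normal projection. We treat $\chi_3f$ and $(1-\chi_3)f$ separately.

On the support of $\chi_3$ we have $\omega_3\le2\omega(\sigma)$. Take a partition of unity $\{\phi_\alpha(y)\}$ subordinate to cubes of side $2R$ and centres $\lambda t_\alpha$. Take also cut-off functions $\tilde\phi_\alpha$, equal to $1$ on these cubes and supported in their doubles. We may assume that the overlaps are bounded and that the derivatives of $\phi_\alpha,\tilde\phi_\alpha$ are $O(1/R)$. We keep only the indices for which $\phi_\alpha\chi_3\not\equiv0$.

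For each of them, Lemma \ref{l:lin} gives a solution $v_\alpha$ of
$$
J_{X_{t_\alpha}}v_\alpha=\Pi_{X_{t_\alpha}}(\phi_\alpha\chi_3f)\qquad\text{on the slab }\{\varsigma\le0,\ \varsigma+\tau(t_\alpha)\ge-5T\}.
$$
The slab has height $O(T)$, so the support of the datum is covered by a bounded number of balls $B_R$. Moreover, $\sigma=\varsigma+\tau(t_\alpha)+o(1)$ on the support of $\tilde\phi_\alpha$. Hence $\|v_\alpha/\omega\|_{H^{k+2}}\le T^{C_3}$ there, with $C_3$ independent of $C_2$. Put
$$
v_{\rm out}=\chi_4\,\Pi_X\sum_\alpha\tilde\phi_\alpha v_\alpha,
$$
so that $\|v_{\rm out}\|_*\le CT^{C_3}$. Then
$$
\|J_Xv_{\rm out}-\chi_3f\|_{**}\le CT^{C_3}\Big(\frac1R+\frac{RT}\lambda+\frac1\Lambda\Big).
$$
The first term comes from the commutators with the $\tilde\phi_\alpha$. The second comes from \eqref{e:freeze}, which controls the differences between the operators and between the projections. The third comes from the commutator with $\chi_4$, on whose support $\omega\le C\Lambda^{-4}$ and $\omega_3\ge\Lambda^{-3}$. We fix $C_2>C_3$, so that this error tends to zero.

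On the support of $1-\chi_3$ we have $\omega_3\le C\Lambda^{-3}$. Use the fixed right inverse of Lemma \ref{l:soft}$(i)$ to solve
$$
\lambda^{-2}J_\varphi w=J_{\lambda\varphi}w=\Pi_\varphi\big((1-\chi_3)f\big)\qquad\text{on }K.
$$
Passing between the metrics $g$ and $\lambda^2g$, and summing over balls, costs a power of $\lambda$ that depends only on $m$. We can thus fix $C_0=C_0(m)$ so that $\|w\|_{H^{k+2}(K)}\le\lambda^{C_0}\Lambda^{-3}=\lambda^{-1}\Lambda^{-2}$ for large $\lambda$. Put $v_{\rm in}=(1-\chi_2)\Pi_Xw$. Then $\|v_{\rm in}\|_*\le C/\lambda$.

On the support of $1-\chi_2$, the map $X-\lambda\varphi$ and its derivatives are $O(e^{-T})=O(\Lambda^{-2})$. On the support of $D\chi_2$ we have $\omega_3\ge\Lambda^{-2}$. Therefore
$$
\|J_Xv_{\rm in}-(1-\chi_3)f\|_{**}\le C\big(\Lambda^{-2}+\lambda^{-1}\Lambda^{-1}+\lambda^{-1}\big),
$$
the three terms being due to the projections, to the coefficients, and to the commutator with $\chi_2$. The field $v=v_{\rm out}+v_{\rm in}$ has the required properties, and \eqref{e:G} follows.

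\medskip\noindent\emph{Step 3: the nonlinear equation.} Write $\HH_X(v)=H(X)+J_Xv+\mathcal N(v)$. On a unit ball centred at $p$, the derivatives of $X/\ell_*(p)$ range in a compact set of jets of immersions. By homogeneity and the algebra property of $H^k$, on this ball
$$
\|\mathcal N(v)-\mathcal N(v')\|_{H^k}\le C\ell_*(p)^{-3}\big(\|v\|_{H^{k+2}}+\|v'\|_{H^{k+2}}\big)\|v-v'\|_{H^{k+2}},
$$
provided that the norms of $v$ and $v'$ are small compared with $\ell_*(p)$. By \eqref{e:weights} we obtain
$$
\|\mathcal N(v)-\mathcal N(v')\|_{**}\le C\lambda^{\gamma-1}\big(\|v\|_*+\|v'\|_*\big)\|v-v'\|_*
$$
as long as $\lambda^{\gamma-1}(\|v\|_*+\|v'\|_*)$ is small. On the other hand, \eqref{e:error} gives $\|H(X)\|_{**}\le T^C/\lambda$.

Since $\gamma<2$, we have $T^C\lambda^{\gamma-2}\to0$ for every $C$. Hence, for large $\lambda$, the map $v\mapsto-\mathcal G(H(X)+\mathcal N(v))$ is a contraction of a ball of radius $T^{C_4}/\lambda$ into itself, for a suitable $C_4$. Its fixed point satisfies
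\begin{equation}\label{e:v}
\sum_{j\le4}|D^jv|\le CT^{C_4}\lambda^{-1}\omega_2=o(\ell_*).
\end{equation}
Thus $\tilde\varphi=(X+v)/\lambda$ is a minimal immersion, of class $C^4$ on $K$ and smooth in the interior.

\medskip\noindent\emph{Step 4: conclusion.} For large $\lambda$ the layer lies in $\mathcal U$ and misses a fixed neighbourhood of $Q$. Off the layer, $\tilde\varphi$ is the normal graph of $v/\lambda$ over $\varphi$, and $\omega_2=\Lambda^{-2}$. So \eqref{e:v} and interior elliptic estimates give $(i)$.

On the layer, \eqref{e:freeze} and \eqref{e:v} show that, in the coordinates $(t,s)$,
\begin{equation}\label{e:newg}
g_{\tilde\varphi}=(1+o(1))\,c^2(\ell^2ds^2+S),\qquad g=(1+o(1))\,c^2(ds^2+h),
\end{equation}
where $\ell$ and $S$ are evaluated at $(\sigma,h(t))$. Now $(iii)$ follows from \eqref{e:metric}.

Since $x(\sigma)-\sigma=O(T)$ on the layer and $\ell_*\le C\lambda$, we have $\tilde\varphi-\varphi=W+o(1)$, where
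$$
W=\lambda^{-1}\chi_5\,c\,O(t)\big(0,0,(\rho_j(\sigma)e^{i\lambda t_j})_j\big).
$$
By Lemma \ref{l:model}$(ii)$ and the choice of $\tau_1$, on the layer
$$
|W|=\lambda^{-1}\chi_5\,c\,|\rho(\sigma)|=L_1(t)\,e^{(\sigma-\tau_1)/\sqrt d}+o(1).
$$
We have $\sigma\le\tau_1$, with equality at the boundary points where $L>0$. Together with \eqref{e:O} and the continuity of $L$ and $V$, this gives $(ii)$.

The function $|W|$ vanishes on $Q$, and on the layer its differential is $c\,\partial_\sigma|\rho|\,ds+o(\ell)$. As $|\rho'|\le\ell$, \eqref{e:newg} shows that $|W|$ is $(1+o(1))$-Lipschitz for $g_{\tilde\varphi}$. This gives $(iv)$.

Finally, fix $\lambda$ and compose $\tilde\varphi$ with an embedding $K\to\inte K$ which is the identity near $Q$ and is $C^1$-close to the identity. This preserves $(i)$--$(iv)$, and the new map extends minimally beyond $\partial K$.
\end{proof}

\subsection*{Proof of Theorems \ref{t:unif} and \ref{t:main}}

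We first move the whole boundary. Call $\Psi\in C^\infty(K\times\R^n)$ \emph{admissible} if there are constants $0<a\le b$ such that its Hessian in the variable $x\in\R^n$ satisfies $2a\le\nabla^2_x\Psi\le2b$. We write $\Psi[\varphi](p)=\Psi(p,\varphi(p))$.

\begin{lemma}\label{l:round}
There is $N=N(m)$ with the following property. Let $\varphi\colon K\to\R^n$ be a minimal immersion, $\Psi$ admissible, $L\ge0$ continuous on $K$, $Q\subset\inte K$ compact and $\eps>0$. Then $\varphi$ can be approximated on $Q$ by minimal immersions $\tilde\varphi\colon K\to\R^n$ such that
\begin{gather*}
-\eps<\Psi[\tilde\varphi]-\Psi[\varphi]<bL^2+\eps\ \text{ on }K,\qquad\Psi[\tilde\varphi]-\Psi[\varphi]>aL^2-\eps\ \text{ on }\partial K,\\
\dd(g_{\tilde\varphi},g_\varphi)<\eps\ \text{ on }K,\qquad\dist_{\tilde\varphi}(Q,\partial K)>N^{-1/2}\min_{\partial K}L-\eps.
\end{gather*}
\end{lemma}

\begin{proof}
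Take a maximal $r$-separated set in $(\partial K,g_\varphi)$, and let $U_i$ be the closed balls of radius $2r$ about its points. For small $r$, each ball meets at most $N(m)-1$ others. So the balls split into $N$ families, each consisting of pairwise disjoint balls. Choose neighbourhoods $\mathcal U_i$ of the $U_i$ in $K$, disjoint within each family.

Let $\vartheta_0>0$ satisfy $(C_1+2)^N\vartheta_0<\min\{\eps,\eps_0\}$. For small $r$, normal coordinates on each $U_i$ have distortion less than $\vartheta_0$. Take continuous functions $\phi_i\ge0$ on $K$, with $\phi_i|_{\partial K}$ supported in the interior of $U_i$, such that $\sum\phi_i\le1$ with equality on $\partial K$.

Apply Lemma \ref{l:fund} to the balls one at a time, family after family. For $U_i$ use the function $L_i=\sqrt{\phi_i}\,L$, and let $V$ be $\nabla_x\Psi$ evaluated along the current immersion. There are finitely many steps, so the sum of the errors can be made as small as we like. By $(i)$, $(iii)$ and induction, after $j$ families the distortion from $g_\varphi$ is at most $((C_1+2)^j-1)\vartheta_0$. Hence the hypothesis $\vartheta\le\eps_0$ always holds, and the final distortion is less than $\eps$.

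By $(ii)$ and Taylor's formula, up to a small error the $i$-th step increases $\Psi[\,\cdot\,]$ by an amount between $0$ and $bL_i^2$, and by at least $aL_i^2$ on $\partial K$. Summing over $i$ gives the estimates for $\Psi$. Finally, each $p\in\partial K$ has $L_i(p)\ge N^{-1/2}L(p)$ for some $i$. The lower bound $(iv)$ for its distance from $Q$ is almost preserved by the later steps, because of $(iii)$.
\end{proof}

\begin{lemma}\label{l:iter}
Let $\varphi,\Psi,Q,\eps$ be as in Lemma \ref{l:round}, and let $B>0$.
\begin{itemize}
\item[$(i)$] The immersion $\varphi$ can be approximated on $Q$ by minimal immersions $\tilde\varphi$ of $K$ such that $|\Psi[\tilde\varphi]-\Psi[\varphi]|<\eps$, $\dd(g_{\tilde\varphi},g_\varphi)<\eps$ and $\dist_{\tilde\varphi}(Q,\partial K)>B$.
\item[$(ii)$] If $\Psi[\varphi]<B+1$, then $\varphi$ can be approximated on $Q$ by minimal immersions $\tilde\varphi$ of $K$ such that $\Psi[\varphi]-\eps<\Psi[\tilde\varphi]<B+1$ on $K$ and $\Psi[\tilde\varphi]>B$ on $\partial K$.
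\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Apply Lemma \ref{l:round} $j$ times, with $L\equiv j^{-2/3}$ and very small errors. After each application, replace $Q$ by a larger compact domain of $\inte K$ whose boundary is at distance more than $L/(2\sqrt N)$ from the previous one. The later applications approximate on the larger domain, so they preserve this inequality. In the end $\dist_{\tilde\varphi}(Q,\partial K)>j^{1/3}/(2\sqrt N)$, while $|\Psi[\tilde\varphi]-\Psi[\varphi]|\le2bj^{-1/3}$. It remains to take $j$ large.

$(ii)$ Apply Lemma \ref{l:round} with $L^2=(B+1-\Psi[\varphi])/(2b)$ and a small error. The function $B+1-\Psi[\,\cdot\,]$ stays positive on $K$, and on $\partial K$ it is multiplied by at most $1-a/(3b)$. Finitely many repetitions make it smaller than $1$ on $\partial K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unif}]
We define minimal embeddings $\varphi_j$ of $K$, $j\ge1$, and compact domains $Q_j$ exhausting $\inte K$. Given $\varphi_{j-1}$ and $Q_{j-1}$, apply Lemma \ref{l:iter}$(i)$ with $\Psi(p,x)=|x-\varphi_{j-1}(p)|^2$, and then Lemma \ref{l:soft}$(ii)$. Since $n>2m$, for any $\eps_j>0$ we obtain a minimal embedding $\varphi_j$ and a large domain $Q_j\Supset Q_{j-1}$ such that
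$$
\|\varphi_j-\varphi_{j-1}\|_{C^0(K)}+\|\varphi_j-\varphi_{j-1}\|_{C^j(Q_{j-1})}+\max_K\dd(g_{\varphi_j},g_{\varphi_{j-1}})<\eps_j
$$
and $\dist_{\varphi_j}(Q_{j-1},\partial Q_j)>1$. This inequality is stable under small further changes, and so are the following three properties of $\varphi_j$:
\begin{itemize}
\item it is an immersion on $Q_j$;
\item it separates the pairs of points of $K$ at $g_{\varphi_0}$-distance at least $1/j$;
\item it maps $\partial K$ into a fixed finite union of open balls whose radii $r_l$ satisfy $\sum r_l^{d+1/j}<1/j$.
\end{itemize}
If the $\eps_j$ decrease fast enough, the limit $\varphi$ has all these properties for every $j$. Then $\varphi$ is a topological embedding, $(a)$ and $(b)$ hold, and $\varphi(\partial K)$ has Hausdorff dimension at most $d$. Equality holds because this set has topological dimension $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
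Exhaust $D$ by compact convex sets $D_1\Subset D_2\Subset\cdots$. Let $\theta_j\ge0$ be a smooth convex function on $\R^n$, with bounded Hessian, which vanishes on $D_j$ and is at least $j$ outside $D_{j+1}$. A multiple of the mollified squared distance from an intermediate convex set has these properties. Then $\psi=1+|x|^2+\sum\theta_j$ is a convex exhaustion function of $D$. Its partial sums $\psi_j$ are admissible, and $\{\psi_j<j\}\subset D_{j+1}$, where $\psi_j=\psi$. So Lemma \ref{l:iter} can be applied with $\Psi=\psi$, and it keeps the immersions inside $D$.

There is an exhaustion $K=K_0\Subset K_1\Subset\cdots$ of $M$ by compact smooth domains in which $K_{i+1}$ is obtained from $K_i$ by adding a collar and at most one handle, of index at most $m-1$. Indeed, start with an exhaustion by domains whose complements have no relatively compact components. Each component of the region between two consecutive domains meets the outer boundary, so its $m$-handles can be cancelled \cite[Theorem 8.1]{Mi}.

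We construct minimal immersions $\varphi_i\colon K_i\to D$ with $\psi\circ\varphi_i>i$ on $\partial K_i$, starting from $\varphi_0$. Each $\varphi_{i+1}$ will be an embedding, as close as desired to $\varphi_i$ on $K_i$, such that
\begin{equation}\label{e:ind}
\psi\circ\varphi_{i+1}>i\ \text{ on }K_{i+1}\setminus\inte K_i,\qquad\dist_{\varphi_{i+1}}(K_i,\partial K_{i+1})>1.
\end{equation}

Suppose that $\varphi_i$ is given. Let $Z$ be the core of the handle, prolonged so that $\partial Z\subset\partial K_i$, with $Z=\emptyset$ if there is no handle. Since $\dim Z\le m-1$, it lies in a two-sided hypersurface. The set $\{x\in D:\psi(x)>i\}$ is the complement in $D$ of a compact convex set, so it is $(n-2)$-connected. Therefore $\varphi_i$ extends smoothly to a neighbourhood of $K_i\cup Z$ in such a way that $Z$ is mapped into this set. As $n\ge2m$, a small perturbation away from $K_i$ makes the extension an immersion. By Lemma \ref{l:soft}$(iii)$ we may approximate it by a minimal immersion of a neighbourhood of $K_i\cup Z$.

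The domain $K_{i+1}$ embeds into any neighbourhood of $K_i\cup Z$ by a map which is the identity on $K_i$. Composing with such a map, we obtain a minimal immersion $K_{i+1}\to D$ that approximates $\varphi_i$ and satisfies the first condition in \eqref{e:ind}. Now apply Lemma \ref{l:iter}$(ii)$ with $Q=K_i$ and a large $B>i+1$, then Lemma \ref{l:iter}$(i)$, and finally Lemma \ref{l:soft}$(ii)$. If the errors are small, the result is the required $\varphi_{i+1}$.

If the approximations are close enough, the $\varphi_i$ converge smoothly on compact sets to an injective minimal immersion $\varphi\colon M\to D$, close to $\varphi_0$ on $K$, which satisfies \eqref{e:ind} for every $i$. The first condition shows that $\varphi$ is proper in $D$, hence an embedding. The second shows that it is complete.
\end{proof}

\section{The essential spectrum and open questions}\label{s:spec}

In \cite{BJM}, essential spectrum is obtained from infinitely many disjoint balls with controlled geometry. We refine this idea by inserting almost flat disks whose boundaries approach the unit sphere. A Hardy inequality then decouples them from the rest of the submanifold.

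For rational numbers $r\in(0,1)$ and $\delta\in(0,r^2/4)$, let $P_r$ be an affine $m$-plane that meets $\B^n$ in a disk of radius $r$, and set $\Sigma_{r,\delta}=\{x\in P_r:1-|x|^2\ge\delta\}$.

\begin{lemma}\label{l:spec}
Let $\varphi\colon M\to\B^n$ be a complete minimal immersion. Suppose that for each pair $(r,\delta)$ there are embeddings $\iota_j\colon\Sigma_{r,\delta}\to M$ such that $\varphi\circ\iota_j$ converges in $C^2$ to the inclusion. Then \eqref{e:spec} holds.
\end{lemma}

\begin{proof}
Write the positive first eigenfunction of $\B^m$ as $\Phi(|x|^2)$, and let $\lambda_1=\lambda_1(\B^m)$. In terms of Bessel functions, $\Phi(s)=s^{-\nu/2}J_\nu(\sqrt{\lambda_1s})$ with $\nu=m/2-1$. The function $\Phi''$ is a positive multiple of $s^{-(\nu+2)/2}J_{\nu+2}(\sqrt{\lambda_1s})$, so it is positive on $[0,1]$. Thus, on $M$,
$$
\Delta\Phi(|\varphi|^2)=2m\Phi'+4|\varphi^\top|^2\Phi''\le2m\Phi'+4|\varphi|^2\Phi''=-\lambda_1\Phi.
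$$
Barta's inequality gives $\sigma(-\Delta)\subset[\lambda_1,+\infty)$.

Next, let $w=1-|\varphi|^2$. Since $\Delta w=-2m$, we have $-\Delta\sqrt w=q\sqrt w$, where
$$
q=\frac mw+\frac{|\nabla w|^2}{4w^2}.
$$
Hence $\int q\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty(M)$. Suppose that $\mu=\lambda_1/r^2$ is not in the spectrum. Then $\Delta+\mu\colon H^1_0\to H^{-1}$ is invertible, and by duality
\begin{equation}\label{e:res}
\int u^2\le C\,\|(\Delta+\mu)u\|_{H^{-1}}^2\le C\int q^{-1}|(\Delta+\mu)u|^2\qquad\text{for all }u\in C_c^\infty(M).
\end{equation}
Transplanting functions by $\iota_j$ and letting $j\to\infty$, we see that the inequality between the two integrals also holds on the flat disk $P_r\cap\B^n$, with the same constant $C$.

Let $u$ be the first eigenfunction of this disk, whose eigenvalue is $\mu$. Test the inequality with $u_\delta=u\,\chi(w/\delta-1)$, where $\chi$ is the cut-off function of Lemma \ref{l:fund}. The function $(\Delta+\mu)u_\delta$ is supported in $\{\delta\le w\le2\delta\}$, a set of volume $O(\delta)$. On this set $u=O(\delta)$, so $(\Delta+\mu)u_\delta=O(1/\delta)$, while $q^{-1}=O(\delta^2)$. The right-hand side of \eqref{e:res} is thus $O(\delta)$, whereas the left-hand side tends to $\int u^2>0$. This is a contradiction.

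The numbers $\lambda_1/r^2$ are dense in $[\lambda_1,+\infty)$, so the spectrum is the whole half-line. Having no isolated points, it coincides with the essential spectrum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spec}]
Let $\Sigma_1,\Sigma_2,\dots$ list each disk $\Sigma_{r,\delta}$ infinitely often.

$(a)$ We construct minimal embeddings $\varphi_i\colon K_i\to\B^n$, where the $K_i$ exhaust $M$ and satisfy the hypothesis of Theorem \ref{t:main}. Start from a small flat ball. Given $\varphi_i$, choose a small closed ball $B_i\subset M\setminus K_i$ and extend $\varphi_i$ by a diffeomorphism $B_i\to\Sigma_i$. By Theorem \ref{t:main}, this map can be approximated on $K_i\cup B_i$ by a complete minimal embedding $M\to\B^n$. Let $\varphi_{i+1}$ be its restriction to a domain $K_{i+1}\Supset K_i\cup B_i$ so large that $\dist_{\varphi_{i+1}}(K_i,\partial K_{i+1})>1$.

If the approximations are close enough, the limit is a complete injective minimal immersion into $\B^n$ to which Lemma \ref{l:spec} applies.

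$(b)$ We argue in the same way, with $m=2$, $n=3$ and each $K_i$ a closed disk. Given $\varphi_i$, join it to $\Sigma_i$ by an immersed band in $\B^3$. Lemma \ref{l:soft}$(iii)$, applied to the core arc of the band, gives a minimal immersion into $\B^3$ of a closed disk that contains $K_i$ and a copy of $\Sigma_i$ in its interior. By \cite[Theorem 1.1]{ADFL}, recalled in item $(iii)$ of the Introduction, this immersion is a uniform limit of complete conformal minimal immersions of the open disk. Since the maps are harmonic, the convergence is smooth on compact sets. Restrict one of them to a large closed disk $K_{i+1}$, and make it self-transverse by Lemma \ref{l:soft}$(ii)$.

The union of the $K_i$ is an open disk. If the approximations are close enough, the limit $\varphi$ is complete and self-transverse, and it satisfies \eqref{e:spec}. If $\varphi$ factored through a non-trivial covering, two distinct points would have the same image and the same tangent plane. This contradicts self-transversality.
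\end{proof}

\subsection*{Open problems}

\begin{itemize}
\item[$(1)$] Our proof uses $2(m-1)$ normal directions for the waves, and one more to keep them orthogonal to $V$. We expect that this restriction can be removed for immersions.
\begin{conjecture}
If $n>m\ge2$, every immersion of an open $m$-manifold into $\R^n$ is regularly homotopic to a complete bounded minimal immersion.
\end{conjecture}
\item[$(2)$] Theorem \ref{t:unif} almost preserves the conformal class of a given minimal immersion. Can every conformal class on a compact manifold with boundary be realized by a minimal immersion, up to an arbitrarily small distortion?
\item[$(3)$] Which closed subsets of $[\lambda_1(\B^m),+\infty)$ occur as the essential spectrum of a complete minimal $m$-submanifold of the unit ball?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c, F.J. L\'opez, \emph{Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves.} Proc. London Math. Soc. \textbf{111} (2015), 851--886.
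\bibitem{AF} A. Alarc\'on, F. Forstneri\v c, \emph{The Calabi--Yau problem, null curves, and Bryant surfaces.} Math. Ann. \textbf{363} (2015), 913--951.
\bibitem{AGL} A. Alarc\'on, J. Globevnik, F.J. L\'opez, \emph{A construction of complete complex hypersurfaces in the ball with control on the topology.} J. Reine Angew. Math. \textbf{751} (2019), 289--308.
\bibitem{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order.} J. Math. Pures Appl. \textbf{36} (1957), 235--249.
\bibitem{AM} S. Aryan, A.D. McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions.} arXiv:2602.16048.
\bibitem{BJM} G.P. Bessa, L.P. Jorge, L. Mari, \emph{On the spectrum of bounded immersions.} arXiv:1211.6059.
\bibitem{BJM2} G.P. Bessa, L.P. Jorge, L. Mari, \emph{On the principal eigenvalue of the truncated Laplacian, and submanifolds with bounded mean curvature.} arXiv:2109.14740.
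\bibitem{BJMo} G.P. Bessa, L.P. Jorge, J.F. Montenegro, \emph{The spectrum of the Martin--Morales--Nadirashvili minimal surfaces is discrete.} J. Geom. Anal. \textbf{20} (2010), 63--71.
\bibitem{Ca} E. Calabi, \emph{Problems in differential geometry.} Proc. United States--Japan Seminar in Differential Geometry (Kyoto, 1965), Nippon Hyoronsha, Tokyo, 1966, 170.
\bibitem{CLY} S.Y. Cheng, P. Li, S.T. Yau, \emph{Heat equations on minimal submanifolds and their applications.} Amer. J. Math. \textbf{106} (1984), 1033--1065.
\bibitem{CM} T.H. Colding, W.P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces.} Ann. of Math. \textbf{167} (2008), 211--243.
\bibitem{DD} B. Drinovec Drnov\v sek, \emph{Complete proper holomorphic embeddings of strictly pseudoconvex domains into balls.} J. Math. Anal. Appl. \textbf{431} (2015), 705--713.
\bibitem{FMM} L. Ferrer, F. Mart\'in, W.H. Meeks III, \emph{Existence of proper minimal surfaces of arbitrary topological type.} Adv. Math. \textbf{231} (2012), 378--413.
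\bibitem{Gl} J. Globevnik, \emph{A complete complex hypersurface in the ball of $\C^N$.} Ann. of Math. \textbf{182} (2015), 1067--1091.
\bibitem{JX} L.P. Jorge, F. Xavier, \emph{A complete minimal surface in $\R^3$ between two parallel planes.} Ann. of Math. \textbf{112} (1980), 203--206.
\bibitem{LL} E. Lee, H. Lee, \emph{Generalizations of the Choe--Hoppe helicoid and Clifford cones in Euclidean space.} arXiv:1410.3418.
\bibitem{Mal} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution.} Ann. Inst. Fourier \textbf{6} (1956), 271--355.
\bibitem{MM} F. Mart\'in, S. Morales, \emph{Complete proper minimal surfaces in convex bodies of $\R^3$.} Duke Math. J. \textbf{128} (2005), 559--593.
\bibitem{MN} F. Mart\'in, N. Nadirashvili, \emph{A Jordan curve spanned by a complete minimal surface.} Arch. Ration. Mech. Anal. \textbf{184} (2007), 285--301.
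\bibitem{Mi} J. Milnor, \emph{Lectures on the $h$-cobordism theorem.} Princeton University Press, 1965.
\bibitem{Na} N. Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces.} Invent. Math. \textbf{126} (1996), 457--465.
\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings.} Ann. of Math. \textbf{60} (1954), 383--396.
\bibitem{Yau} S.T. Yau, \emph{Review of geometry and analysis.} Asian J. Math. \textbf{4} (2000), 235--278.
\end{thebibliography}
\end{document}
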